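\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bE}{\mathbf E}
\newcommand{\bA}{\mathbf A}
\newcommand{\p}{\mathbf p}
\newcommand{\eps}{\varepsilon}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

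\title[Boundary tangent cones of stationary varifolds]{Uniqueness of tangent cones to stationary varifolds at boundaries with arbitrary multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $V$ be an integral $m$-varifold with bounded mean curvature outside an $(m-1)$-dimensional submanifold $\Gamma$ of class $C^{1,\alpha}$. We prove that $V$ has a unique tangent cone at every local minimum of its density along $\Gamma$. For a current with boundary $Q\cur{\Gamma}$ this covers all points of density $Q/2$, which removes the minimizing hypothesis from the uniqueness theorem of Fleschler. The convergence has a power rate if $m=2$ or if the current is area minimizing, and at least a logarithmic rate in general.

We also prove uniqueness at every boundary point with a convex barrier. This holds for arbitrary stationary varifolds, without integrality, rectifiability or any condition on the density.
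\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Allard's boundary regularity theorem \cite{AllB} applies to stationary varifolds, but only at points of density $1/2$. For a $C^2$ boundary taken with multiplicity $Q>1$, Fleschler \cite{Fle} proved that an area minimizing current has a unique tangent cone at each point of density $Q/2$, and hence at each boundary point with a convex barrier. Minimality enters his proof through the Lipschitz approximation, the height bound and the theory of Dir-minimizing functions. The present paper shows that uniqueness follows from stationarity alone, in every dimension, codimension and multiplicity.

We measure the tilt of the varifold against the family of all half-planes with a given boundary, so that no reference cone has to be chosen. Two first variation identities show that this tilt controls how fast the approximate tangent cone can move. Under a convex barrier, the same identities show that the tilt is summable over dyadic scales. At a minimum of the density, summability follows from an inequality of \L ojasiewicz type.

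\subsection{History}
Uniqueness of tangent cones for one-dimensional stationary varifolds goes back to Allard and Almgren \cite{AA}. Kol\'a\v r \cite{Kol} showed that it fails at interior points of general stationary rectifiable $2$-varifolds. At the boundary, Bourni \cite{Bou} extended Allard's theorem to $C^{1,\alpha}$ boundaries. Uniqueness for two-dimensional minimizers is due to Hirsch and Marini \cite{HM} when $Q=1$, and to De Lellis, Nardulli and Steinbr\"uchel \cite{DNS} for all $Q$. For minimizers with $Q=1$, flat points which minimize the density along the boundary are treated in \cite{DDHM}.

The proof in \cite{Fle} follows Simon's method for cylindrical cones \cite{SimC}, in the form developed in \cite{DMS}. That method also gives uniqueness of interior tangent cones made of half-planes in special classes of varifolds, such as two-valued graphs \cite{BK} and certain stable hypersurfaces \cite{MW}. We know of no earlier uniqueness theorem at boundary points of higher multiplicity, for $m\ge2$, which assumes only stationarity.

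Several of our tools have predecessors. Lemma \ref{l:angular} is a quantitative form of the computation by which Allard classified cones in a wedge \cite[Lemma 5.1]{AllB}; see also \cite[Section 4]{Fle}. Colding and Minicozzi \cite{CM} obtain a related integrability of the tilt for varifolds in a slab. The circular projection is taken from \cite{Fle}. The use of the monotonicity formula along the spine, and of the field $\varphi y$ in Proposition \ref{p:mass}, comes from \cite{SimC}. The use of \L ojasiewicz inequalities to prove uniqueness originates in \cite{SimL}.

\subsection{Results}
We work in the following setting.

\begin{assumption}\label{a:main}
Let $m\ge2$, $n\ge1$, $0<\alpha\le1$ and $\Lambda\ge0$. Let $\Gamma\ni0$ be a relatively closed $(m-1)$-dimensional $C^{1,\alpha}$ submanifold of $\bB_1\subset\RR^{m+n}$, without boundary. Let $V$ be an $m$-varifold in $\bB_1$ with $\|V\|(\Gamma)=0$ and
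\[
|\delta V(X)|\le\Lambda\int|X|\,d\|V\|\qquad\text{for all }X\in C^1_c(\bB_1\setminus\Gamma;\RR^{m+n}).
\]
\end{assumption}

Locally, this includes varifolds which are stationary outside $\Gamma$ in a $C^2$ submanifold $\Sigma$. The density $\Theta(V,p)$ exists at each $p\in\Gamma$ by Theorem \ref{t:mono}. Put $L=T_0\Gamma$, write $z=(x,y)\in L\times L^\perp$, and let $\Sp^n$ be the unit sphere of $L^\perp$.

\begin{definition}
For $\theta\in\Sp^n$ let $H_\theta=L+[0,\infty)\theta$. A \emph{generalized open book} is a varifold $\bC_\nu=\int|H_\theta|\,d\nu(\theta)$, where $\nu$ is a finite measure on $\Sp^n$. It is an \emph{open book} if $\nu$ is a finite sum of Dirac masses with positive integer weights.
\end{definition}

Rates of convergence are measured by the $L^2$ height excess
\[
\bE(V,\bC,\bB_R)=R^{-m-2}\int_{\bB_R}\dist(z,\spt\|\bC\|)^2\,d\|V\|(z).
\]

\begin{main}[Uniqueness at minimum density points]\label{t:1}
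Let $V,\Gamma$ be as in Assumption \ref{a:main}, with $V$ integral. Suppose that $\Theta(V,p)\ge\Theta(V,0)>0$ for all $p\in\Gamma$ near $0$. Then $V$ has a unique tangent cone $\bC$ at $0$, and $\bC$ is an open book. For small $R$ the following hold.
\begin{enumerate}[(a)]
\item Suppose that $m=2$, or that $V$ is the varifold of an integral current with boundary supported in $\Gamma$ which is area minimizing in a $C^2$ submanifold. Then $\bE(V,\bC,\bB_R)\le CR^\kappa$ for some $\kappa>0$.
\item If $m\ge4$, then $\bE(V,\bC,\bB_R)\le C_\kappa|\log R|^{-\kappa}$ for every $\kappa<\frac2{m-3}$. If $m=3$, this holds for every $\kappa$.
\end{enumerate}
\end{main}

No orientation is assumed, and the half-planes of $\bC$ may have any directions and multiplicities. For currents we obtain the next statement. It contains the uniqueness theorem of \cite{Fle}, where $T$ is area minimizing and $\Gamma$ is $C^2$, and in that case (a) gives a power rate.

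\begin{main}[Stationary currents]\label{t:2}
Let $T$ be an integral current with $\partial T=Q\cur\Gamma$ in $\bB_1$, $Q\geq1$, whose varifold satisfies Assumption \ref{a:main}. If $\Theta(T,0)=Q/2$, then Theorem \ref{t:1} applies, and the tangent cone at $0$ is also unique as a current.
\end{main}

Under a barrier condition neither integrality nor a hypothesis on the density is needed.

\begin{main}[Convex barrier]\label{t:3}
Let $V,\Gamma$ be as in Assumption \ref{a:main}. Suppose that one of the following holds.
\begin{enumerate}[(a)]
\item There are $\xi\in\Sp^n$, $\lambda\in(0,1]$ and radii $s_j\downarrow0$ such that $y\cdot\xi\ge\lambda|y|-o(s_j)$ on $\spt\|V\|\cap\bB_{s_j}$.
\item $\Lambda=0$ and, near $0$, the set $\Gamma\cup\spt\|V\|$ lies in a closed ball whose boundary contains $0$.
\end{enumerate}
Then $V$ has a unique tangent cone $\bC$ at $0$, and $\bC$ is a generalized open book. If $V$ is integral and $\Theta(V,0)>0$, then $\bC$ is an open book and $\bE(V,\bC,\bB_R)\le C|\log R|^{-\kappa}$ for some $\kappa>0$ and all small $R$.
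\end{main}

For integral $V$, condition (a) says that \emph{one} tangent cone lies in a wedge $\{y\cdot\xi\ge\lambda|y|\}$. The local convex barrier of \cite{Fle} is a special case. Next suppose that $V$ has compact support and is stationary outside a closed submanifold $\Gamma$ of the boundary of a bounded uniformly convex $C^2$ domain. Then (b) holds at every point of $\Gamma$, by the convex hull property.

With no further hypothesis, uniqueness holds almost everywhere.

\begin{main}\label{t:4}
Let $V,\Gamma$ be as in Assumption \ref{a:main}. At $\mathcal H^{m-1}$-almost every $p\in\Gamma$ the tangent cone is unique, and it is a generalized open book with spine $T_p\Gamma$.
\end{main}

Theorems \ref{t:1} and \ref{t:2} are false for $C^1$ boundaries (Example \ref{x:C1}), and without integrality there is no rate (Example \ref{x:norate}). We do not decide whether a power rate holds for all stationary currents or integral varifolds when $m\ge3$; see Remark \ref{r:open}.

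\subsection{Basic definitions}
We refer to \cite{SimB} for varifolds and currents, including the interior monotonicity formula and the compactness theorems. We write $\bB_s(p)$ for open balls in $\RR^{m+n}$ and $B_s(w)$ for those in $\RR^m$. The orthogonal projection onto a plane $S$ is $\p_S$. In an integral with respect to $dV(z,S)$ we write $v^\perp=v-\p_Sv$ and $\nabla^S=\p_S\nabla$. The varifold $V_R$ is the image of $V$ under $z\mapsto z/R$, and a tangent cone at $0$ is a subsequential limit of $V_R$ as $R\to0$.

For $z=(x,y)\notin L$ put $r=|y|$, $\theta=y/r$ and $\pi_\theta=L\oplus\RR\theta$. The circular projection is $\pi_\circ(z)=(x,r)\in\RR^m$. The \emph{tilt} is
\begin{equation}\label{e:tilt}
e(z,S)=\tfrac12|\p_S-\p_{\pi_\theta}|^2=\tr(\p_S\p_{\pi_\theta^\perp})=\tr(\p_{S^\perp}\p_{\pi_\theta})=r^2|\nabla^S\theta|^2.
\end{equation}
Thus $|v^\perp|\le\sqrt e\,|v|$ for every $v\in\pi_\theta$, in particular for $v=z$ and $v=y$.

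A vector field $Z=(Z^x,Z^r)$ on the half-space $\{r\ge0\}\subset\RR^m$ lifts to $\hat Z=Z^x\circ\pi_\circ+(Z^r\circ\pi_\circ)\theta$. Identify $\pi_\theta$ with $\RR^m$, and let $A$ be the bilinear form $A(v,v')=v^\perp\cdot v'^\perp$ on it. Then $A\ge0$ and $\tr A=e$. Since $D\hat Z$ equals $DZ$ on $\pi_\theta$ and $Z^r/r$ times the identity on $\pi_\theta^\perp$,
\begin{equation}\label{e:lift}
\dv_S\hat Z=\dv Z-A:DZ+\frac{Z^r}{r}\,e.
\end{equation}

We fix $a=\alpha/2$ and $K=8m$. Estimates involving $R$ are asserted for all sufficiently small $R$. Constants $C,c>0$ may depend on $V$, $\Gamma$ and fixed exponents, but not on $R$. Dependence on other parameters is shown by subscripts.

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{s:prelim} contains the monotonicity formula, a criterion for uniqueness and the proof of Theorem \ref{t:4}.
\item Section \ref{s:barrier} proves uniqueness under a convex barrier.
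\item Section \ref{s:reduction} reduces Theorems \ref{t:1} and \ref{t:2} to an excess decay lemma.
\item Sections \ref{s:nc} and \ref{s:height} establish the non-concentration estimates and the height bounds.
\item Section \ref{s:decay} proves the excess decay lemma.
\item Section \ref{s:further} proves the rate in Theorem \ref{t:3} and gives the examples.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{Monotonicity formula}
The next two statements are essentially those of \cite{AllB,Bou}. We prove them because we do not assume rectifiability. For $z\notin\Gamma$ near $0$ let $d=\dist(z,\Gamma)$, let $q=q(z)$ be a Borel choice of nearest point of $\Gamma$, and put
\[
\vartheta=(z-q)/d,\qquad\pi(z)=T_q\Gamma\oplus\RR\vartheta,\qquad e_\Gamma=\tfrac12|\p_S-\p_{\pi(z)}|^2.
\]

\begin{lemma}\label{l:fv}
There is $R_0>0$ with the following properties.
\begin{enumerate}[(i)]
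\item There is a function $u_\Gamma$ on $\bB_{R_0}$ with $d/2\le u_\Gamma\le2d$, which outside $\Gamma$ is smooth and satisfies $\dv_S\nabla u_\Gamma\ge0$ for every $S$.
\item The function $e_\Gamma/d$ is locally $V$-integrable in $\bB_{R_0}$.
\item Let $X$ and $\phi\ge0$ be of class $C^1_c(\bB_{R_0})$. Suppose that, on $\Gamma$, the component of $X$ normal to $\Gamma$ has length at most $\phi$. Then
\[
|\delta V(X)|\le\int\big(\Lambda|X|+2|\nabla\phi|\big)\,d\|V\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take a Whitney partition of unity $\{\chi_j\}$ of the complement of $\Gamma$, and points $q_j\in\Gamma$ nearest to the Whitney cubes. Define $\rho>0$ by $\rho^2=\sum_j\chi_j\dist(\cdot,q_j+T_{q_j}\Gamma)^2$. At $z\in\spt\chi_j$, the squared distances to $q_j+T_{q_j}\Gamma$ and to the fixed plane $q+T_q\Gamma$ have $k$-th derivatives which differ by $O(d^{2+\alpha-k})$, for $k\le2$. Hence
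\[
\rho=d+O(d^{1+\alpha}),\qquad\nabla\rho=\vartheta+O(d^\alpha),\qquad\rho D^2\rho=\p_{\pi(z)^\perp}+O(d^\alpha).
\]
In particular $\rho\dv_S\nabla\rho=e_\Gamma+O(\rho^\alpha)$ and $|\nabla^S\rho|^2\ge1-e_\Gamma-C\rho^\alpha$. If $R_0$ is small, $u_\Gamma=\rho+\rho^{1+a}$ therefore satisfies $|\nabla u_\Gamma|\le2$ and
\[
\dv_S\nabla u_\Gamma\ge\frac{e_\Gamma}{\rho}+a\rho^{a-1}(1-e_\Gamma)-C\rho^{\alpha-1}\ge\frac{e_\Gamma+a\rho^a}{2\rho}+2\Lambda.
\]
This proves (i).

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Testing Assumption \ref{a:main} with $\phi\,\chi(\rho/\delta)\nabla u_\Gamma$ gives
\[
\int\phi\,\chi(\rho/\delta)\frac{e_\Gamma+a\rho^a}{2\rho}\,dV+\frac1\delta\int\phi\,\chi'(\rho/\delta)|\nabla^S\rho|^2\,dV\le2\int|\nabla\phi|\,d\|V\|.
\]
Letting $\delta\to0$ shows that $(e_\Gamma+\rho^a)/\rho$ is locally integrable, which gives (ii). It follows that $\delta^{-1}\chi'(\rho/\delta)(e_\Gamma+\rho^a)\to0$ in $L^1_{\rm loc}(V)$, and then that
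\[
\limsup_{\delta\to0}\frac1\delta\int\phi\,\chi'(\rho/\delta)\,d\|V\|\le2\int|\nabla\phi|\,d\|V\|.
\]
For $v\in T_q\Gamma$ we have $|v\cdot\p_S\vartheta|=|v^\perp\cdot\vartheta^\perp|\le e_\Gamma|v|$. So for $X,\phi$ as in (iii), $|X\cdot\nabla^S\rho|\le\phi+C_{X,\phi}(e_\Gamma+\rho^\alpha)$. Testing with $\chi(\rho/\delta)X$ and letting $\delta\to0$ proves (iii).
\end{proof}

\begin{theorem}[Monotonicity formula]\label{t:mono}
There is $C_0$ such that the function $\Theta_b(p,s)=\exp(C_0s^\alpha)\|V\|(\bB_s(p))/(\omega_ms^m)$ satisfies
\begin{equation}\label{e:mono}
\int_{\bB_s(p)\setminus\bB_t(p)}\frac{|(z-p)^\perp|^2}{|z-p|^{m+2}}\,dV\le C\big(\Theta_b(p,s)-\Theta_b(p,t)\big)
\end{equation}
for $p\in\Gamma$ near $0$ and small $0<t<s$.
\end{theorem}

\begin{proof}
Let $\varphi$ be smooth and nonincreasing, with $\varphi=1$ on $[0,\frac12]$ and $\varphi=0$ on $[1,\infty)$. With $\varphi$ and $\varphi'$ evaluated at $|z-p|/s$, put
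\[
I(s)=\int\varphi\,d\|V\|,\qquad J(s)=\int|\varphi'|\frac{|(z-p)^\perp|^2}{s|z-p|}\,dV.
\]
The field $X=(z-p)\varphi$ has $\delta V(X)=mI-sI'+J$. Lemma \ref{l:fv}(iii) applies with $\phi=Cs^{1+\alpha}\varphi$ and gives $\delta V(X)\le\Lambda sI+Cs^{1+\alpha}I'$. Hence $(\exp(C_0s^\alpha)s^{-m}I)'\ge\frac12s^{-m-1}J$, with $C_0$ independent of $\varphi$. Integrate, and let $\varphi$ increase to the indicator function of $[0,1)$.
\end{proof}

Together with interior monotonicity, this gives $\|V\|(\bB_s(z))\le Cs^m$ for all small balls near $0$. By a covering argument,
\begin{equation}\label{e:tube}
\|V_R\|(\bB_{2K}\cap\{r\le t\})\le Ct\qquad\text{for }t>0.
\end{equation}
In particular $L$ is a null set for $V$ near $0$, and for every tangent cone.

Call a field $X$ \emph{admissible} if it is Lipschitz, compactly supported in $\bB_K$, of class $C^1$ outside $L$, and maps $L$ into $L$. On $R^{-1}\Gamma$ its normal component is at most $CR^\alpha\Lip X$. Applying Lemma \ref{l:fv}(iii) to mollifications of $X$, we obtain
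\begin{equation}\label{e:almost}
|\delta V_R(X)|\le CR^\alpha\Lip X\qquad\text{for admissible }X.
\end{equation}

\subsection{The tilt excess}
Put $\Theta=\Theta(V,0)$, and define
\begin{gather*}
E(R)=\int_{\bB_1}e\,dV_R,\qquad E_1(R)=\int_{\bB_1}r\,e\,dV_R,\qquad D(R)=\int_{\bB_1\setminus\bB_{1/2}}|z^\perp|^2\,dV_R,\\
W(R)=\Theta_b(0,R)-\Theta+R^a.
\end{gather*}
Both $E_1$ and $D$ are at most $E$, which is bounded. The function $W$ is positive and increasing, it tends to $0$ with $R$, and
\begin{equation}\label{e:DW}
D(R)+R^a\le C\big(W(R)-W(R/2)\big).
\end{equation}
Consequently $\int_0D(R)\,dR/R<\infty$.

Fix a smooth $\psi\ge0$ which is positive exactly on $(\frac12,1)$, normalized so that $\int_{H_\theta}r^2\psi(|z|)\,d\mathcal H^m=1$. Let $\Phi(z)=\int_{|z|}^\infty t\psi(t)\,dt$. Then $\nabla\Phi=-\psi(|z|)z$, and $\Phi$ is a positive constant on $\bB_{1/2}$. For $f\in C^2(\Sp^n)$ define
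\[
\nu_R(f)=\int f(\theta)\,r^2\psi(|z|)\,d\|V_R\|,\qquad\mathcal Q_R(f)=\int\Phi\;\p_S:\nabla^2f(\theta)\,dV_R.
\]
Here $\nabla^2f$ is the spherical Hessian, a form on $T_\theta\Sp^n=\pi_\theta^\perp$, extended by zero. By \eqref{e:tilt}, $\p_S:\nabla^2f$ lies between $e$ times its least eigenvalue and $e$ times its greatest eigenvalue on $\pi_\theta^\perp$.

\begin{lemma}\label{l:angular}
For every $f\in C^2(\Sp^n)$,
\begin{align}
|\mathcal Q_R(f)|&\le C\|\nabla f\|_\infty D(R)^{1/2}+C\|f\|_{C^2}R^\alpha,\label{e:cacc}\\
\Big|R\frac{d}{dR}\nu_R(f)-\mathcal Q_R(f)\Big|&\le C\|f\|_{C^2}\big(E(R)^{1/2}D(R)^{1/2}+R^\alpha\big).\label{e:drift}
\end{align}
\end{lemma}

\begin{proof}
The field $Y=r\,(\nabla f)(\theta)=r^2\nabla(f\circ\theta)$ is Lipschitz, vanishes on $L$ and is orthogonal to $z$. Its derivative is $\nabla^2f+\nabla f\otimes\theta-\theta\otimes\nabla f$, so $\dv_SY=\p_S:\nabla^2f$. Therefore
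\begin{align*}
\dv_S(\Phi Y)&=\Phi\,\p_S:\nabla^2f+\psi\,z^\perp\cdot Y,\\
\dv_S(fr^2\psi z)&=-\psi\,z^\perp\cdot Y+fr^2\big((m+2)\psi+|z|\psi'\big)-f\Big[\frac{r^2\psi'}{|z|}|z^\perp|^2+2\psi\,y^\perp\cdot z^\perp\Big].
\end{align*}
Both fields are admissible. The first identity and \eqref{e:almost} give \eqref{e:cacc}.

In the sum of the two identities the terms $\psi\,z^\perp\cdot Y$ cancel. The square bracket vanishes outside $\bB_1\setminus\bB_{1/2}$ and is bounded by $C\sqrt e\,|z^\perp|$. Finally,
\[
R\frac{d}{dR}\nu_R(f)=-\int fr^2\big((m+2)\psi+|z|\psi'\big)\,d\|V_R\|.
\]
Now \eqref{e:drift} follows from \eqref{e:almost}.
\end{proof}

\begin{proposition}[Criterion for uniqueness]\label{p:crit}
If $E(R)\to0$, every tangent cone at $0$ is a generalized open book $\bC_\nu$ with $\nu(\Sp^n)=2\Theta$. If
\[
\tau(R):=\int_0^RE(t)\frac{dt}t+R^\alpha<\infty,
\]
then $E(R)\to0$, the tangent cone $\bC_\nu$ is unique, and $|\nu_R(f)-\nu(f)|\le C\|f\|_{C^2}\tau(R)$. If in addition $V$ is integral and $\Theta>0$, then $\bC_\nu$ is an open book and $\bE(V,\bC_\nu,\bB_R)\le C\tau(2R)$.
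\end{proposition}

\begin{proof}
Let $E(R)\to0$ and let $\bC$ be a tangent cone. It is stationary outside $L$, and $S=\pi_\theta$ holds $\bC$-almost everywhere. Test $\bC$ with $f(\theta)\hat Z$, where $Z$ has compact support in $\{r>0\}$. This shows that $(\pi_\circ)_\#(f\|\bC\|)$ has zero gradient in the half-space, so it is a constant $\nu(f)$ times Lebesgue measure. Since $\|\bC\|(L)=0$, we get $\bC=\bC_\nu$. The density of $\bC$ is $\Theta$, so $\nu(\Sp^n)=2\Theta$.

Now let $\tau<\infty$. Since $E(R)\le2^mE(t)$ for $t\in[R,2R]$, we have $E(R)\to0$. By \eqref{e:drift}, $|R\frac d{dR}\nu_R(f)|\le C\|f\|_{C^2}(E(R)+R^\alpha)$. So $\nu_R(f)$ converges, at the stated rate. If $V_{R_j}\to\bC_\nu$, the limit is $\nu(f)$. Hence $\nu$ does not depend on the sequence.

If $V$ is integral, so is $\bC_\nu$ outside $L$, by Allard's compactness theorem. Then $\nu=\sum Q_i\delta_{\theta_i}$ is a finite sum with integer weights. For $f=\prod_i|\theta-\theta_i|^2$ we have $\nu(f)=0$ and $\dist(z,\spt\|\bC_\nu\|)^2\le Cr^2f(\theta)$. By Fubini's theorem,
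\[
R^{m+2}\,\bE(V,\bC_\nu,\bB_R)\le C\int_0^{2R}t^{m+1}\nu_t(f)\,dt\le CR^{m+2}\tau(2R).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:4}]
The statement is local, and locally $\int_\Gamma|z-p|^{-m}\,d\mathcal H^{m-1}(p)\le C/d(z)$. By Lemma \ref{l:fv}(ii), $e_\Gamma|z-p|^{-m}$ is therefore $V$-integrable near $p$ for almost every $p$. Move such a point to the origin. On $\bB_R$ the plane $T_q\Gamma$ is within $CR^\alpha$ of $L$, and $z-q=y+O(R^{1+\alpha})$. Hence $|\p_{\pi(z)}-\p_{\pi_\theta}|\le CR^a$ where $r\ge R^{1+a}$. Using \eqref{e:tube} on the rest of the ball, we get
\[
E(R)\le2R^{-m}\int_{\bB_R}e_\Gamma\,dV+CR^a.
\]
So $\tau<\infty$, and Proposition \ref{p:crit} applies.
\end{proof}

\section{Convex barrier assumption}\label{s:barrier}

We first show that either hypothesis of Theorem \ref{t:3} confines $V$ to a wedge at all small scales.

\begin{lemma}\label{l:wedge}
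Under the hypotheses of Theorem \ref{t:3} there are $\xi\in\Sp^n$ and $\lambda>0$, possibly smaller than in (a), such that
\begin{equation}\label{e:wedge}
y\cdot\xi\ge\lambda r-C|z|^{1+a}\qquad\text{on }\spt\|V\|\text{ near }0.
\end{equation}
\end{lemma}

\begin{proof}
We use the following maximum principle. Let $u$ be continuous on $\overline\bB_s$ and smooth in $\bB_s\setminus\Gamma$, where $\dv_S\nabla u>\Lambda|\nabla u|$ for all $S$. If $u\le M$ on $\spt\|V\|\cap(\partial\bB_s\cup\Gamma)$, then $u\le M$ on $\spt\|V\|\cap\bB_s$. To see this, test with $\chi(u)\nabla u$, where $\chi\geq0$ is smooth, nondecreasing, and vanishes exactly on $(-\infty,M+\eps]$.

\emph{Case (b).} Let $z_*$ be the center of the ball. Then $|z|^2\le2z\cdot z_*$ on $(\Gamma\cup\spt\|V\|)\cap\overline\bB_s$ for some small $s$, and in particular $z_*\in L^\perp$. The maximum principle applies to $u=\frac12|z|^2-2z\cdot z_*+\frac s4u_\Gamma$ with $M=0$. It gives $\frac s8d\le2y\cdot z_*$ on the support. Since $d\ge r-C|z|^{1+\alpha}$, \eqref{e:wedge} follows.

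\emph{Case (a).} Put $\eps_k=4^{-ak}\eps_0$, $\lambda_0=\lambda$ and $\lambda_{k+1}=\lambda_k-(m+1)\eps_k$. Choose $\eps_0$ so small that $\lambda_k\ge\lambda/2$ for all $k$. Let $t_k=4^{-k}s_j/2$, with $j$ large. It suffices to prove that
\begin{equation}\label{e:ind}
\lambda_kr-y\cdot\xi\le\eps_kt_k\qquad\text{on }\spt\|V\|\cap\overline\bB_{t_k}.
\end{equation}
For $k=0$ this is the hypothesis. Assume it for $k$, let $\zeta\in\Sp^n$, and put
\[
u=\lambda_{k+1}\,y\cdot\zeta-y\cdot\xi+\frac{\eps_k}{t_k}\big(mr^2-|x|^2\big).
\]
For every $m$-plane $S$ we have $\tr(\p_S\p_L)\le m-1$ and $\tr(\p_S\p_{L^\perp})\ge1$. Hence $\dv_S\nabla u\ge2\eps_k/t_k>\Lambda|\nabla u|$ in $\bB_{t_k}$. On $\spt\|V\|\cap\partial\bB_{t_k}$, \eqref{e:ind} gives $u\le(m+1)\eps_k(r^2/t_k-r)\le0$. On $\Gamma\cap\bB_{t_k}$ we have $u\le Ct_k^{1+\alpha}\le\eps_kt_k/16$. These inequalities hold for all $k$ once $j$ is large.

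By the maximum principle, $u\le\eps_kt_k/16$ on $\spt\|V\|\cap\bB_{t_k}$. Taking the supremum over $\zeta$, we obtain on $\spt\|V\|\cap\overline\bB_{t_{k+1}}$
\[
\lambda_{k+1}r-y\cdot\xi\le\eps_kt_k/8\le\eps_{k+1}t_{k+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of uniqueness in Theorem \ref{t:3}]
Let $f(\theta)=-\theta\cdot\xi$, so that $\p_S:\nabla^2f=(\theta\cdot\xi)e$. By \eqref{e:wedge}, $\theta\cdot\xi\ge\lambda/2$ on $\spt\|V_R\|\cap\bB_1$, except where $r\le CR^a$. By \eqref{e:tube},
\begin{equation}\label{e:coercive}
\mathcal Q_R(f)\ge cE(R/2)-CR^a.
\end{equation}
Combining this with \eqref{e:drift} gives
\[
cE(R/2)\le R\frac d{dR}\nu_R(f)+CE(R)^{1/2}D(R)^{1/2}+CR^a.
\]
Fix a small $R_*$ and integrate against $dR/R$ over $[t,R_*]$. Recall that $\nu_R(f)$ and $E(R)$ are bounded, and that $\int_0D\,dR/R<\infty$. We find that $I_t=\int_t^{R_*}E\,dR/R$ satisfies $I_t\le C+CI_t^{1/2}$, uniformly in $t$. So $\tau<\infty$, and Proposition \ref{p:crit} applies.
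\end{proof}

The rate for integral $V$ is proved in Section \ref{s:further}.

\section{Main reductions}\label{s:reduction}

In this section we deduce Theorems \ref{t:1} and \ref{t:2} from the following lemma. In case (a) of Theorem \ref{t:1} put $\gamma=\frac12$. In case (b) fix any $\gamma\in(\frac1m,\frac1{m-1})$.

\begin{lemma}[Excess decay]\label{l:decay}
Assume the hypotheses of Theorem \ref{t:1}, and let $\beta=\frac1{2-2\gamma}\in(\frac12,1]$. There is $\sigma\in(0,\frac12)$ such that
\begin{align}
W(2R)&\le C\big(E(KR)+R^a\big),\label{e:d1}\\
E(R/2)&\le\tfrac18E(KR)+C\big(W(2R)-W(\sigma R/2)\big)^\beta.\label{e:d2}
\end{align}
\end{lemma}

We also need an elementary fact about sequences.

\begin{lemma}\label{l:seq}
Let $\beta\in(\frac12,1]$, and let $U_k>0$ satisfy $U_k^{1/\beta}\le C(U_k-U_{k+1})$ for all $k\geq1$. If $\beta=1$, then $U_k$ decays geometrically. If $\beta<1$ and $\frac12\le\beta'\le1$, then
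\[
\sum_{j\ge k}(U_j-U_{j+1})^{\beta'}\le Ck^{1-\beta'/(1-\beta)}.
\]
\end{lemma}

\begin{proof}
The case $\beta=1$ is clear. Otherwise put $l=1/\beta-1$. By convexity, $U_{k+1}^{-l}-U_k^{-l}\ge lU_k^{-1/\beta}(U_k-U_{k+1})\ge c$, so $U_k\le Ck^{-\beta/(1-\beta)}$. By H\"older's inequality, the sum over $k\le j<2k$ is at most $k^{1-\beta'}U_k^{\beta'}\le Ck^{1-\beta'/(1-\beta)}$. The exponent is negative, so the dyadic blocks can be summed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
Let $R_k=(2K)^{-k}R_*$ with $R_*$ small. Put $W_k=W(R_k)$ and $F_k=E(R_k)^{1/\beta}$. Fix an integer $J$ with $(2K)^{1-J}\le\sigma$, and put $d_k=W_k-W_{k+J}$. Then $d_k\ge cR_k^a$ and $W_k\le W_{k+1}+d_k$, and all these sequences are bounded. Lemma \ref{l:decay} with $R=R_k/K$ gives
\[
W_k\le C(F_k+d_k)^\beta,\qquad F_{k+1}\le\tfrac14F_k+C_1d_k.
\]
Define $U_k=F_k+(C_1+1)(W_k+\dots+W_{k+J-1})$. Then
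\[
U_k-U_{k+1}\ge\tfrac34F_k+d_k,\qquad U_k\le C(F_k+d_k)^\beta.
\]
So Lemma \ref{l:seq} applies, and $E(R_k)\le C(U_k-U_{k+1})^\beta$. Moreover $\tau(R_k)\le C\sum_{j\ge k}E(R_j)+R_k^\alpha$.

If $\gamma=\frac12$, it follows that $\tau(R)\le CR^\kappa$ for some $\kappa>0$. Otherwise, taking $\beta'=\beta$,
\[
\tau(R)\le C|\log R|^{-2\gamma/(1-2\gamma)}.
\]
As $\gamma\uparrow\frac1{m-1}$, the number $2\gamma/(1-2\gamma)$ tends to $\frac2{m-3}$ if $m\ge4$ and to $\infty$ if $m=3$. Proposition \ref{p:crit} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
We check that $\Theta(T,p)\ge Q/2$ for all $p\in\Gamma$, by the projection argument of \cite[Section 3]{Fle}. Take $p$ as the origin. A subsequence of the rescalings of $T$ converges to a current $T_\infty$ with boundary $Q\cur L$. By the constancy theorem, $(\pi_\circ)_\#T_\infty$ is the half-space with multiplicity $Q$. The map $\pi_\circ$ is $1$-Lipschitz and preserves norms, so $\|T_\infty\|(\bB_1)\ge Q\omega_m/2$. Lower semicontinuity of mass gives the claim.

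Thus Theorem \ref{t:1} applies at $0$. Let $\bC=\sum Q_i|H_i|$ be the tangent cone, so that $\sum Q_i=Q$, and orient $H_i$ so that $\partial\cur{H_i}=\cur L$. A tangent current $T_\infty$ satisfies $\|T_\infty\|\le\|\bC\|$. By the constancy theorem, $T_\infty=\sum Q_i'\cur{H_i}$ with $|Q_i'|\le Q_i$ and $\sum Q_i'=Q$. Hence $Q_i'=Q_i$.
\end{proof}

\section{Non-concentration estimates}\label{s:nc}

\subsection{Mass and tilt}
We first bound the mass ratios by the tilt. The next lemma is in the spirit of Allard's strong constancy lemma \cite{AllI}. An estimate of the same kind for varifolds near a plane appears in \cite[Lemma 2.5]{OAI}.

We use the following fact: on a cube, every $\zeta\in C_c^\infty$ with zero integral equals $\dv Z$ for some $Z\in C_c^\infty$ with $\|Z\|_{C^1}\le C\|\zeta\|_{C^1}$. It is proved by integrating in one variable at a time.

\begin{lemma}\label{l:integer}
Let $U\subset\RR^m$ be an open cube, and let $\psi_0\in C_c^\infty(U)$ have integral $1$. Let $N\in L^1(U)$ be integer valued, with $|\int N\dv Z|\le\eps\|DZ\|_\infty$ for all $Z\in C_c^\infty(U;\RR^m)$. Then $\int N\psi_0$ is within $C\eps$ of an integer, where $C$ depends only on $U$ and $\psi_0$.
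\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, $\int N\dv Z=\int DZ:dF$ for a matrix valued measure $F$ of mass at most $\eps$. Fix a ball $B$ with $\overline B\subset U$, and $\chi\in C_c^\infty(U)$ equal to $1$ near $\overline B$. Let $\eta_\delta$ be a radial mollifier, and let $G_\delta$ be its convolution with the fundamental solution of the Laplacian.

For $w\in B$ and small $\delta$, the field $Z=\chi\nabla G_\delta(\cdot-w)$ satisfies
\[
\dv Z=\eta_\delta(\cdot-w)-\psi_0+\zeta,\qquad\zeta=\psi_0+\nabla\chi\cdot\nabla G_\delta(\cdot-w).
\]
The function $\zeta$ has zero integral and is bounded in $C^1$, uniformly in $w$ and $\delta$. So $|\int N\zeta|\le C\eps$, and
\[
\Big|N*\eta_\delta(w)-\int N\psi_0\Big|\le\Big|\int\chi\,D^2G_\delta(\cdot-w):dF\Big|+C\eps.
\]
The integral on the right is a sum of second order Riesz transforms of the entries of $\eta_\delta*(\chi F)$. By the weak $(1,1)$ inequality of Calder\'on and Zygmund, it is at most $C\eps$ on a subset of $B$ of measure $|B|/2$. Since $N*\eta_\delta\to N$ in measure and $N$ is integer valued, the lemma follows.
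\end{proof}

\begin{proposition}\label{p:mass}
Let $V$ be integral, and suppose that $E(R)\to0$. Then
\[
\Theta_b(p,2R)\le\Theta+C\big(E_1(KR)+R^\alpha\big)\qquad\text{for all }p\in\Gamma\cap\bB_{3R}.
\]
\end{proposition}

\begin{proof}
Put $\mu=(\pi_\circ)_\#\|V_R\|$ and $\eps=E_1(KR)+R^\alpha$. Let $Z$ be smooth and supported in $(-7,7)^{m-1}\times[0,7)$, with $|DZ|+|Z^r|/r\le Mr$. Its lift is admissible, so \eqref{e:lift} and \eqref{e:almost} give
\begin{equation}\label{e:const}
\Big|\int\dv Z\,d\mu\Big|\le CM\eps.
\end{equation}

\emph{Step 1: away from the spine.} Let $U=(-1,1)^{m-1}\times(1,3)$. Fix $\psi_0=\psi_1(x)\psi_2(r)\in C_c^\infty(U)$, where both factors have integral $1$. Let $N(w)$ count the points of $V_R$ in $\pi_\circ^{-1}(w)$ with multiplicity. The Jacobian of $\pi_\circ$ on $S$ is $\det(I-A)^{1/2}\in[1-e,1]$. By the area formula, $\mu-N\,dw$ is a nonnegative measure with mass at most $C\eps$ in $U$.

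By \eqref{e:const} and Lemma \ref{l:integer}, $\int\psi_0\,d\mu$ is within $C\eps$ of an integer. By Proposition \ref{p:crit}, it tends to $2\Theta$ as $R\to0$. Hence $2\Theta$ is an integer and, for small $R$,
\begin{equation}\label{e:avg}
\Big|\int\psi_0\,d\mu-2\Theta\Big|\le C\eps.
\end{equation}

\emph{Step 2: up to the spine.} Let $\varphi_0$ be smooth and nonincreasing, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Let $p'=\p_L(p/R)$ and $\varphi(z)=\varphi_0(|z-p'|)$. This is a smooth function of $(x,r)$, even in $r$, and $\nabla\varphi\in\pi_\theta$. Therefore
\[
\dv_S(\varphi y)=\varphi\tr(\p_S\p_{L^\perp})+r\partial_r\varphi-(\nabla\varphi)^\perp\cdot y^\perp\ge\varphi+r\partial_r\varphi-Cre.
\]
With $\zeta=-r\partial_r\varphi$, \eqref{e:almost} gives $\int\varphi\,d\mu\le\int\zeta\,d\mu+C\eps$. The functions $\zeta$ and $\varphi$ have the same integral $c_\varphi$ over the half-space, and $|\zeta|\le Cr^2$, $|D\zeta|\le Cr$.

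Put $\bar\zeta(x)=\int_0^\infty\zeta\,dr$. Solve $\dv Z'=\bar\zeta-c_\varphi\psi_1$ with compact support in $(-7,7)^{m-1}$, and define
\[
Z^x=\psi_2(r)Z'(x),\qquad Z^r=\int_0^r\big(\zeta(x,t)-\bar\zeta(x)\psi_2(t)\big)\,dt.
\]
Then $\dv Z=\zeta-c_\varphi\psi_0$ and $|DZ|+|Z^r|/r\le Cr$. By \eqref{e:const} and \eqref{e:avg}, $\int\varphi\,d\mu\le2\Theta c_\varphi+C\eps$.

Replacing $p'$ by $p/R$ changes $\int\varphi\,d\|V_R\|$ by at most $CR^\alpha$. The resulting integral, divided by $2c_\varphi$, is an average of the mass ratios of $V$ at $p$ over radii in $[2R,3R]$. By Theorem \ref{t:mono}, this average is at least $\Theta_b(p,2R)-CR^\alpha$.
\end{proof}

\subsection{The tilt near the spine}
The minimum property of the density is used only in the next proposition.

\begin{proposition}\label{p:nc}
Under the hypotheses of Theorem \ref{t:1}, $E(R)\to0$. Moreover, for every $\sigma\in(0,1]$,
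\begin{equation}\label{e:nc}
\int_{\bB_1\cap\{r\le\sigma\}}e\,dV_R\le C\sigma E(KR)+CR^a,
\end{equation}
where $C$ does not depend on $\sigma$.
\end{proposition}

\begin{proof}
For $x'\in L$ with $|x'|\le2$, let $p(x')$ be the point of $R^{-1}\Gamma$ above $x'$. Then $|p(x')-x'|\le CR^\alpha$. Let $z=(x,y)\in\bB_1$ with $r\ge R^a$. If $|x'-x|\le r$, then $|z-p(x')|\le2r$ and
\[
|(z-p(x'))^\perp|^2\ge\tfrac12|y^\perp+(x-x')^\perp|^2-CR^{2\alpha}.
\]
When we average $|y^\perp+(x-x')^\perp|^2$ over $|x'-x|\le r$, the cross term drops out. By \eqref{e:tilt}, the average is at least $r^2e/(m+1)$. Since $R^{2\alpha}/r^2\le R^\alpha$, we obtain
\[
e(z,S)\le Cr\int_{|x'-x|\le r}\frac{|(z-p(x'))^\perp|^2}{|z-p(x')|^{m+2}}\,dx'+CR^\alpha.
\]
Integrate this over $\bB_1\cap\{R^a\le r\le\sigma\}$. Use Fubini's theorem, then \eqref{e:mono} with $t\to0$, and then $\Theta(V,p)\ge\Theta$. On $\{r<R^a\}$ use \eqref{e:tube}. The result is
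\begin{equation}\label{e:nc0}
\int_{\bB_1\cap\{r\le\sigma\}}e\,dV_R\le C\sigma\sup_{p\in\Gamma\cap\bB_{3R}}\big(\Theta_b(p,2R)-\Theta\big)+CR^a.
\end{equation}
For fixed $s$ and small $R$ we have $\Theta_b(p,2R)\le\Theta_b(p,s)\le(1+3R/s)^m\Theta_b(0,s+3R)$. Letting $R\to0$ and then $s\to0$ shows that the supremum tends to $0$. Taking $\sigma=1$ gives $E(R)\to0$. Now Proposition \ref{p:mass} applies, and turns \eqref{e:nc0} into \eqref{e:nc}.
\end{proof}

\section{Height bounds}\label{s:height}

This section shows that, away from the spine, the values of $\theta$ cluster near boundedly many points.

\begin{proposition}\label{p:height}
Assume the hypotheses of Theorem \ref{t:1}. Let $\gamma$ be as in Section \ref{s:reduction}, let $\sigma\in(0,\frac12)$, and put $\hat E=E(2R)+R$. There is a Borel set $G\subset\spt\|V_R\|\cap\bB_1\cap\{r\ge\sigma\}$ such that
\begin{equation}\label{e:bad}
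\int_{(\bB_1\cap\{r\ge\sigma\})\setminus G}e\,dV_R\le C_\sigma\big(W(2R)-W(\sigma R/2)\big),
\end{equation}
and such that $\theta(G)$ is covered by at most $C_\sigma$ balls of radius $C_\sigma\hat E^\gamma$.
\end{proposition}

Throughout the section, $\Omega=\bB_2\cap\{r>\sigma/2\}$. For small $R$ this set is disjoint from $R^{-1}\Gamma$.

\subsection{A covering lemma}
The following is a variant of the height bounds for integral varifolds in \cite{Men,BDD}.

\begin{lemma}\label{l:cover}
Let $V'$ be an integral $m$-varifold in an open set $U$, with mean curvature at most $1$ and mass at most $M$. Let $u:U\to\RR^k$ be of class $C^1$, with $Du$ of operator norm at most $1$. Let $b\ne m-2$, $0<\varrho\le1$, $\eps>0$ and $G\subset\spt\|V'\|$. Suppose that each $z_0\in G$ satisfies $\bB_\varrho(z_0)\subset U$ and
\[
\|V'\|(\bB_t(z_0))\le Mt^m,\qquad\int_{\bB_t(z_0)}|\nabla^Su|^2\,dV'\le\eps t^b\qquad\text{for }t\le\varrho.
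\]
Then $u(G)$ is covered by at most $C\varrho^{-m}$ balls of radius $C\eps^{1/\max\{2,m-b\}}$, where $C=C(m,M,b)$.
\end{lemma}

\begin{proof}
Let $\ell>0$ and $z_0\in G$. Put $g=\chi(|u-u(z_0)|/\ell)$, where $\chi$ is a cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. The monotonicity formula with weight $g$ (see \cite[Section 18]{SimB}) gives, in the sense of distributions,
\[
\frac d{dt}\Big(\exp(t)\,t^{-m}\int_{\bB_t(z_0)}g\,d\|V'\|\Big)\ge-\exp(t)\,t^{-m}\int_{\bB_t(z_0)}|\nabla^Sg|\,dV'\ge-\frac{C\eps^{1/2}}\ell\,t^{(b-m)/2}.
\]
At $t=\min\{\ell/2,\varrho\}$ the quantity in parentheses is at least $\omega_m$, because $g=1$ on that ball and $V'$ is integral. From there up to $t=\varrho$ it loses at most $C\eps^{1/2}/\ell$ if $b>m-2$, and at most $C\eps^{1/2}\ell^{(b-m)/2}$ if $b<m-2$.

Choose $\ell$ to be a large multiple of $\eps^{1/\max\{2,m-b\}}$. Then the loss is at most $\omega_m/2$, so the set $\{|u-u(z_0)|<\ell\}$ has mass at least $c\varrho^m$. A $2\ell$-separated subset of $u(G)$ therefore has at most $C\varrho^{-m}$ points.
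\end{proof}

We will apply this lemma to $V_R$ with
\begin{equation}\label{e:choice}
U=\Omega,\qquad u=\sigma\theta/2,\qquad\varrho=\sigma/2.
\end{equation}
In that case $|\nabla^Su|^2\le e$.

\subsection{The general case}
\begin{proof}[Proof of Proposition \ref{p:height} when $m=2$ or $\gamma<\frac1{m-1}$]
Take $b=\frac12$ if $m=2$, and $b=m-1/\gamma$ otherwise. Then $0<b<1$ and $1/\max\{2,m-b\}=\gamma$. For $w_0\in B_1\cap\{r\ge\sigma\}$ and $t\le\sigma/2$, put
\[
\Omega_t=\pi_\circ^{-1}(B_t(w_0))\subset\Omega,\qquad\mathsf a(t)=\int_{\Omega_t}e\,dV_R.
\]
Let $\eta>0$ be a constant to be chosen. Call $w_0$ \emph{good} if $\int_{\Omega_t}|z^\perp|^2\,dV_R\le\eta\,\mathsf a(t)$ for all $t\le\sigma/2$. By Besicovitch's theorem, the other points are covered by countably many balls, with bounded overlap, on which this inequality fails. Let $G$ consist of the points of $\spt\|V_R\|\cap\bB_1\cap\{r\ge\sigma\}$ which project to none of these balls. The left side of \eqref{e:bad} is at most $C\eta^{-1}\int_\Omega|z^\perp|^2\,dV_R$, so \eqref{e:bad} follows from \eqref{e:mono}.

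If $\pi_\circ(z_0)=w_0$, then $\bB_t(z_0)\subset\Omega_t$. By Lemma \ref{l:cover}, it is thus enough to prove that
\begin{equation}\label{e:morrey}
\mathsf a(t)\le C_\sigma\hat E\,t^b\qquad\text{for good }w_0\text{ and }t\le\sigma/2.
\end{equation}
Take orthonormal coordinates $(w_1,w')$ on $\RR^m$, centered at $w_0$, whose first axis has direction $w_0/|w_0|$. A point $z\in\Omega_t$, seen as a vector of $\pi_\theta\cong\RR^m$, is within $t$ of $w_0$. Hence $|w_0|^2A_{11}\le2|z^\perp|^2+2t^2e$, and for good $w_0$
\begin{equation}\label{e:A11}
\int_{\Omega_t}(A_{11}e)^{1/2}\,dV_R\le C\sigma^{-1}(\eta^{1/2}+t)\,\mathsf a(t).
\end{equation}

Fix $\chi\in C_c^\infty((-\frac12,\frac12);[0,1])$ equal to $1$ on $[-\frac14,\frac14]$. For $0<s<\frac14$ define
\begin{gather*}
k(w_1)=\chi\Big(\frac{w_1}{4s}\Big)-4s\chi(w_1),\qquad Z'(w')=\chi(|w'|)\,\nabla\sqrt{s^2+|w'|^2},\\
Z=\Big(-\dv Z'(w')\int_{-\infty}^{w_1}k,\ \ k(w_1)Z'(w')\Big).
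\end{gather*}
The field $Z$ is divergence free. Since $\int k=0$, it has compact support in $\{|w|<1\}$. The Hessian of $\sqrt{s^2+|w'|^2}$ lies between $0$ and $1/s$, and is at least $c/s$ where $|w'|\le s$. Also $|A_{1j}|\le(A_{11}e)^{1/2}$ for all $j$. Consequently, with dimensional constants $c$ and $C$,
\[
A:DZ\ge\frac cs\,\mathbf 1_{\{|w|<s\}}\,e-Ce-C_s(A_{11}e)^{1/2}.
\]

Test $V_R$ with the lift of $tZ(\cdot/t)$. This field is supported in $\Omega$ and bounded by $C_st$, so its first variation is at most $C_sRt$ in absolute value. By \eqref{e:lift} and \eqref{e:A11},
\[
\mathsf a(st)\le Cs\,\mathsf a(t)+C_{s,\sigma}\big((\eta^{1/2}+t)\,\mathsf a(t)+Rt\big).
\]
Since $b<1$, we can fix first $s$, and then $\eta$ and $t_0$, so that $\mathsf a(st)\le\frac12s^b\,\mathsf a(t)+C_\sigma Rt$ for $t\le t_0$. We also have $\mathsf a(t)\le2^mE(2R)$ for every $t\le\sigma/2$. Iteration gives \eqref{e:morrey}.
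\end{proof}

\subsection{The area minimizing case}
Minimality is used only in this subsection. The next lemma is a version of the height bound of \cite[Theorem 3.2]{DMS}. That theorem is stated for smoother ambient manifolds, so we derive what we need from \cite{DS1,DS3}. We write $\bA$ for the supremum of the second fundamental form of $\Sigma$.

\begin{lemma}\label{l:minheight}
Let $T$ be area minimizing in $\Sigma\cap\bB_1$, where $\Sigma$ is a $C^2$ graph. Suppose that $T$ has no boundary in $\bB_1$ and mass at most $M$. Let $\pi$ be an $m$-plane, and let $\eps>0$ satisfy $\int_{\bB_1}|\p_S-\p_\pi|^2\,d\|T\|+\bA\le\eps$. Then $\p_{\pi^\perp}(\spt T\cap\overline\bB_{1/8})$ is covered by at most $C$ balls of radius $C\eps^{1/2}$, where $C=C(m,n,M)$.
\end{lemma}

\begin{proof}
It suffices to consider a sequence with $\eps\to0$. By compactness, a subsequence converges locally, with its mass measures and supports, to a sum of planes parallel to $\pi$. At most $C$ of these planes meet $\overline\bB_{1/8}$, and we treat the part of $T$ near each of them separately.

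So we may assume that $T$ has no boundary in the cylinder over $B_{1/2}\subset\pi$, and that it projects onto $B_{1/2}$ with multiplicity $Q'$, where $1\le Q'\le C$. We may also assume that the cylindrical excess
\[
\mathsf e(w,t)=\frac{\|T\|(\p_\pi^{-1}(B_t(w)))}{\omega_mt^m}-Q'
\]
tends to $0$ for $(w,t)=(0,\frac12)$. Step 1 of the proof of Proposition \ref{p:mass} applies with $\p_\pi$ in place of $\pi_\circ$, on any cube contained in $B_{1/2}$. It shows that fixed smooth averages of $(\p_\pi)_\#\|T\|$ are within $C\eps$ of $Q'$. This measure dominates $Q'$ times Lebesgue measure. Hence $\mathsf e(w,\frac18)\le C\eps$ for $|w|\le\frac18$.

We use two known results. The first follows from the strong and harmonic approximation theorems \cite[Theorems 2.4 and 2.6, Remark 2.5]{DS3}. For each $\eta>0$ there is $\eps_1>0$ such that, if $\bA\le\mathsf e:=\mathsf e(w,t)\le\eps_1$, there is a Dir-minimizing $Q'$-valued map $v$ on $B_{t/4}(w)$ with energy at most $C\mathsf e\,t^m$ and
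\[
(st)^m\,\mathsf e(w,st)\le C\int_{B_{st}(w)}|Dv|^2+C(s^m+\eta)\,\mathsf e\,t^m\qquad\text{for }s\le\tfrac14.
\]
The second is the energy decay of Dir-minimizers \cite[Theorem 3.9 and Proposition 3.10]{DS1}: there is $\delta=\delta(m,Q')\in(0,1)$ with $\int_{B_{st}}|Dv|^2\le Cs^{m-2+2\delta}\int_{B_{t/4}}|Dv|^2$.

Fixing first $s$ and then $\eta$, we obtain
\[
\mathsf e(w,st)\le s^{\delta-2}\,\mathsf e(w,t)+s^{-m}\bA\qquad\text{whenever }\mathsf e(w,t)\le\eps_1.
\]
The last term accounts for the case $\mathsf e(w,t)<\bA$. By iteration, $\mathsf e(w,t)\le C\eps t^{\delta-2}$ as long as the right side is at most $\eps_1$. For these $t$, and for $z_0\in\spt T\cap\overline\bB_{1/8}$, we get
\[
\int_{\bB_t(z_0)}|\p_S-\p_\pi|^2\,d\|T\|\le C\eps\,t^{m-2+\delta}.
\]
For smaller $t$ the same bound follows from $\|T\|(\bB_t(z_0))\le Ct^m$. Now apply Lemma \ref{l:cover} with $u=\p_{\pi^\perp}$ and $b=m-2+\delta$.
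\end{proof}

\begin{proof}[Proof of Proposition \ref{p:height} for minimizers]
Let $T_R$ be the rescaled current, and take $G=\spt T_R\cap\bB_1\cap\{r\ge\sigma\}$. For a compact set $F\subset\Omega$, define the subadditive quantity
\[
\mathsf h(F)=\sum_{j=1}^{n+1}\mathcal L^1\big(\theta_j(F\cap\spt T_R)\big),
\]
where $\theta_j$ are the coordinates of $\theta$. If $\ell>\mathsf h(F)$, every interval of length $\ell$ contains a value which $\theta_j$ omits on $F\cap\spt T_R$. Cutting at such values splits $F\cap\spt T_R$ into finitely many disjoint compact \emph{pieces}, on each of which $\theta$ oscillates by at most $C\ell$. The restriction of $T_R$ to a piece is minimizing and has no boundary in the interior of $F$. By monotonicity, it has mass at least $cs^m$ if the piece contains a point at distance $s$ from the complement of $F$.

Take $F=\overline\bB_s(z_0)\subset\Omega$. At most $C$ pieces meet $\overline\bB_{s/8}(z_0)$. Fix one of them, and let $\pi=\pi_{\theta'}$ for a value $\theta'$ of $\theta$ on it. On this piece,
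\[
|\p_{\pi^\perp}z|\le C\ell,\qquad|\p_S-\p_\pi|^2\le C(e+\ell^2).
\]
By Lemma \ref{l:minheight}, the image under $\p_{\pi^\perp}$ of its intersection with $\overline\bB_{s/8}(z_0)$ is covered by $C$ balls of radius $Cs(\ell+s^{-m/2}\hat E^{1/2})$.

Let $z_1,z_2$ be two points of the piece. On the segment joining them, $D\theta=r^{-1}\p_{\pi_\theta^\perp}$ and $|\p_{\pi_\theta^\perp}-\p_{\pi^\perp}|\le C|\p_{\pi^\perp}z|/r\le C_\sigma\ell$. So $|\theta(z_1)-\theta(z_2)|\le C_\sigma(|\p_{\pi^\perp}(z_1-z_2)|+s\ell)$. Letting $\ell\downarrow\mathsf h(F)$, we conclude that
\begin{equation}\label{e:absorb}
\mathsf h(\overline\bB_{s/8}(z_0))\le C_\sigma s\big(\mathsf h(\overline\bB_s(z_0))+s^{-m/2}\hat E^{1/2}\big).
\end{equation}

Let $\mathsf S$ be the supremum of $s^{m/2}\mathsf h(\overline\bB_s(z))$ over all balls with $s\le s_0$ and $\overline\bB_{4s}(z)\subset\Omega$. It is finite because $\mathsf h$ is bounded. Cover such a ball by $C$ balls of radius $s/16$ centered in it, and apply \eqref{e:absorb} to the concentric balls of radius $s/2$. This gives $\mathsf S\le C_\sigma s_0\mathsf S+C_\sigma\hat E^{1/2}$. Fixing $s_0$ small, we get $\mathsf S\le C_\sigma\hat E^{1/2}$.

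By subadditivity, $\mathsf h(F)\le C_\sigma\hat E^{1/2}$ for $F=\overline\bB_{3/2}\cap\{r\ge3\sigma/4\}$. At most $C_\sigma$ pieces of this set meet $G$, which proves the proposition with $\gamma=\frac12$.
\end{proof}

\section{Proof of the excess decay lemma}\label{s:decay}

\begin{proof}[Proof of Lemma \ref{l:decay}]
By Proposition \ref{p:nc}, $E(R)\to0$. So \eqref{e:d1} is Proposition \ref{p:mass} with $p=0$.

Let $\sigma\in(0,\frac12)$ and $\Delta=W(2R)-W(\sigma R/2)$. By \eqref{e:DW}, $D(R)+R^a\le C\Delta$. Take $G$ from Proposition \ref{p:height}, and cover $\theta(G)$ by balls with centers $\theta_i\in\Sp^n$ and a common radius $\ell$. Whenever two centers are less than $4\ell$ apart, discard one of them and replace $\ell$ by $5\ell$. After at most $C_\sigma$ steps the centers are $4\ell$-separated, the balls still cover $\theta(G)$, and $\ell\le C_\sigma\hat E^\gamma$. In particular $\ell\le1$ for small $R$.

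Let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and define
\[
f(\theta)=\sum_i\chi\Big(\frac{|\theta-\theta_i|}\ell\Big)|\theta-\theta_i|^2.
\]
At most one summand is nonzero at each point. Hence $\|f\|_{C^2}\le C$ and $\|\nabla f\|_\infty\le C\ell$, with $C$ independent of $\sigma$. Where $|\theta-\theta_i|\le\ell$ we have $\nabla^2f=2(\theta\cdot\theta_i)I\ge I$. So $\p_S:\nabla^2f\ge e$ on $G$, and $\p_S:\nabla^2f\ge-Ce$ everywhere. By \eqref{e:cacc},
\[
E(R/2)\le C\int_{\bB_1\setminus G}e\,dV_R+C\ell D(R)^{1/2}+CR^\alpha.
\]
Estimating the integral by \eqref{e:nc} and \eqref{e:bad}, we obtain
\[
E(R/2)\le C\sigma E(KR)+C_\sigma\Delta+C_\sigma\hat E^\gamma\Delta^{1/2}.
\]
Fix $\sigma$ so that $C\sigma\le\frac1{16}$. We have $\hat E\le C(E(KR)+\Delta)$. By Young's inequality, the last term is at most $\frac1{16}E(KR)+C\Delta+C\Delta^{1/(2-2\gamma)}$. Since $\Delta\le C\Delta^\beta$, this proves \eqref{e:d2}.
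\end{proof}

\section{A further study of the rate of convergence}\label{s:further}

\subsection{The rate under a convex barrier}
In Theorem \ref{t:3} the density need not have a minimum at $0$, so \eqref{e:nc} is not available. The weight $r$ in $E_1$ takes its place.

\begin{proof}[Proof of the rate in Theorem \ref{t:3}]
We know from Section \ref{s:barrier} that $E(R)\to0$. Put $\Delta=W(4R)-W(R/K)$. By \eqref{e:DW}, \eqref{e:cacc} and \eqref{e:coercive},
\begin{equation}\label{e:sqrt}
D(R)+R^a\le C\Delta,\qquad E(2R)\le C\Delta^{1/2}.
\end{equation}
Let $\delta=\frac1{(2m+2)(m+2)}$ and $\sigma=\Delta^\delta$. For small $R$ we have $R^{a/2}\le\sigma<\frac12$. By \eqref{e:wedge}, $\theta\cdot\xi\ge\lambda/2$ on $G=\spt\|V_R\|\cap\bB_1\cap\{r\ge\sigma\}$. Apply Lemma \ref{l:cover} with \eqref{e:choice}, $b=-1$ and $\eps=C\Delta^{1/2}$. It covers $\theta(G)$ by finitely many balls whose radii add up to at most $C\sigma^{-m-1}\Delta^{1/(2m+2)}=C\Delta^\delta$.

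Complete $\xi$ to an orthonormal basis $\xi,\xi_1,\dots,\xi_n$ of $L^\perp$. Where $t:=y\cdot\xi$ is positive, put
\[
v_j=\frac{y\cdot\xi_j}t,\qquad Y_j=t^2\nabla v_j=t\,\xi_j-(y\cdot\xi_j)\,\xi.
\]
The field $Y_j$ generates a rotation, so $\dv_SY_j=0$ and $Y_j\cdot z=0$. Where $\theta\cdot\xi\ge\lambda/2$, the $v_j$ are coordinates on the sphere, so $\sum_jt^2|\nabla^Sv_j|^2\ge ce$.

The set $v_j(G)$ lies in finitely many intervals of total length $C\Delta^\delta$. Choose a smooth function $h$ with $h(0)=0$, $0\le h'\le1$ and $|h|\le C\Delta^\delta$, such that $h'=1$ on these intervals. Let $\chi$ be a cutoff equal to $0$ on $(-\infty,\lambda/4]$ and to $1$ on $[\lambda/2,\infty)$. The field $X=\Phi\,\chi(\theta\cdot\xi)\,h(v_j)Y_j$ is admissible, with $\Lip X\le C$. On $\spt\|V_R\|\cap\bB_1$, outside a set of mass $CR^a$,
\[
\dv_SX=\Phi\,h'(v_j)\,t^2|\nabla^Sv_j|^2+\psi\,h(v_j)\,z^\perp\cdot Y_j.
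\]
Using \eqref{e:almost} and summing over $j$, we get $\int_{\bB_{1/2}\cap G}e\,dV_R\le C\Delta^\beta$, where $\beta=\frac12+\delta$. By \eqref{e:sqrt}, the region $\{r<\sigma\}$ contributes at most $C\sigma\Delta^{1/2}=C\Delta^\beta$ to $E_1(R/2)$. Hence $E_1(R/2)\le C\Delta^\beta$.

Proposition \ref{p:mass} now gives $W(R/K)\le C\Delta^\beta$, and so $W(4R)\le C\Delta^\beta$. Thus Lemma \ref{l:seq} applies to $U_k=W(4R_k)$, where $R_k=(4K)^{-k}R_*$. By \eqref{e:sqrt}, $E(2R_k)\le C(U_k-U_{k+1})^{1/2}$. Taking $\beta'=\frac12$ gives $\tau(R)\le C|\log R|^{-\kappa}$ for some $\kappa>0$. Proposition \ref{p:crit} concludes the proof.
\end{proof}

\subsection{Examples}

\begin{example}[$C^1$ boundaries]\label{x:C1}
For $\zeta=u+iv$ in a small upper half-disk, let
\[
F(\zeta)=\log\log(i/\zeta),\qquad X(\zeta)=\operatorname{Re}\int_0^\zeta(1,\,i\cos F,\,i\sin F)\,d\zeta'.
\]
The squares of the components of the integrand sum to zero, so $X$ is a conformal minimal immersion away from $0$. Put $t=\log\log(1/|\zeta|)$. Then $F=t+o(1)$ as $\zeta\to0$, and hence
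\[
X_u=(1,0,0)+o(1),\qquad X_v=-(0,\cos t,\sin t)+o(1).
\]
Near $0$, the image is therefore a stationary integral current whose boundary is a $C^1$ curve with multiplicity $1$. Its density at $0$ is $\frac12$. The oscillation of $t$ on dyadic annuli tends to $0$, while $t\to\infty$. So every half-plane bounded by the first axis is a tangent cone. Products with $\RR^{m-2}$ give examples for all $m$.
\end{example}

\begin{example}[No rate without integrality]\label{x:norate}
Let $Y\subset L^\perp$ be the planar network consisting of the segment $[0,\xi]$ and two rays from $\xi$, meeting at angles of $120^\circ$. Let $c_k>0$ be summable, and put $V=\sum_{k\geq1}c_k|L\times2^{-k}Y|$. This varifold is stationary outside $L$, lies in a wedge, and has constant density along $L$. Its tangent cone is $\bC=(\sum c_k)|H_\xi|$. However, $\bE(V,\bC,\bB_{2^{-j}})\ge c\sum_{k\ge j+2}c_k$, which can tend to zero arbitrarily slowly.
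\end{example}

\begin{remark}\label{r:open}
The logarithmic rate in Theorem \ref{t:1}(b) comes from the exponent $\gamma<\frac1{m-1}$ in Proposition \ref{p:height}. The following computation is only formal. For $m\ge4$, join two nearly coincident half-planes along a ray by a neck whose cross-section is an $(m-1)$-dimensional catenoid of relative size $\eps(R)$. The sheets then make an angle of order $\eps$, and the neck has flux of order $\eps^{m-2}$. Matching the two suggests $R\,\eps'\sim\eps^{m-2}$, and so a height excess of order $|\log R|^{-2/(m-3)}$. We have not constructed such a varifold. Its two sheets would have opposite orientations, so it would not rule out a power rate in Theorem \ref{t:2}.
\end{remark}

\end{document}
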